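\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ls}{\lesssim_*}

\title[The Anderson--Bernoulli model at small disorder]{Absolute continuity of the Furstenberg measure and Lipschitz regularity of the integrated density of states for the Anderson--Bernoulli model at small disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every sufficiently small coupling, the one-dimensional Anderson--Bernoulli model has absolutely continuous Furstenberg measures throughout its spectrum, and its integrated density of states is continuously differentiable on the real line. No arithmetic condition is needed. The same holds for any bounded non-constant i.i.d.\ potential.
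\end{abstract}
\maketitle

\section{Summary}

Consider $H=\Delta+\lambda V$ on $\ell^2(\Z)$, with $(\Delta\psi)_n=\psi_{n+1}+\psi_{n-1}$ and a non-constant i.i.d.\ potential $|V_n|\le1$. The main example is the Anderson--Bernoulli (A-B) model, $V_n=\pm1$. We prove the following for \emph{every} sufficiently small $\lambda>0$.
\begin{itemize}
\item For all $|E|\le2+2\lambda$, the Furstenberg measure $\nu_E$ of the transfer matrices is absolutely continuous. Its density is in $L^p$, where $p$ may be taken arbitrarily large as $\lambda\to0$ (Theorem 1).
\item The integrated density of states (IDS) $\cN$ belongs to $C^1(\R)$. In particular it is Lipschitz (Theorem 2).
\end{itemize}
The band centre and the band edges are included. For the A-B model this proves the Lipschitz conjecture recorded by Bourgain in [B1], and answers his question there on the absolute continuity of $\nu_E$.

Some restriction on $\lambda$ is necessary, by an argument of Halperin (see [S-T]). H\"older continuity of $\cN$ with a positive exponent is classical ([C-K-M], [S-V-W]). It was shown in [B1] that, away from $E=0,\pm2$, both $\dim\nu_E$ and the H\"older exponent of $\cN$ tend to $1$ as $\lambda\to0$. Hart and Vir\'ag [H-V] obtained the exponent $1-O(\lambda)$ in the same range of energies, for general bounded laws of mean zero. To our knowledge this was the best result valid for all small $\lambda$. In [B2], Bourgain proved that $\cN$ is $C^k$ inside the band when $\lambda$ is a small algebraic number of bounded degree and controlled height, with a conjugate of modulus at least $1$. That gives more smoothness than we obtain, for a countable set of couplings. The general criteria for full dimension [H-S] and for absolute continuity [K] of Furstenberg measures assume exponential separation. Such assumptions were recently removed from the dimension formula for self-similar measures on the line ([K-K], [O]). We do not prove the higher smoothness of $\cN$ that is also expected; see \S7.

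Our proof is an induction on the scale $e^{-T}$. In \S1 we show that, whatever the parameters, a product of $n$ transfer matrices has entropy at least $cn$ at scale $e^{-n^4}$. A sizeable part of this entropy lies in some window of scales $[e^{-1.001D},e^{-D}]$, though we have little control over $D$. In \S4 we show that such a window is enough. If the block of $n$ matrices sits at the right depth in the random product, it produces a convolution with a randomly dilated copy of $\nu_E$. Averaging over the dilation removes the component of frequency $e^T$, provided $\nu_E$ satisfies an $L^2$ bound at coarser scales. In \S5 we show that a well placed block occurs with high probability. The outcome is an $L^1$ estimate, which \S3 converts into the $L^2$ bound needed at the next step. The induction is started in \S2.

Several ingredients come from earlier work. The two unipotent matrices of \S1 are used in [S-V-W] and [B2], and the passage to another absolute value appears in [B2]. Lemma 3 is an elementary variant of Breuillard's weak Diophantine property [Br]. Matching the depth of a perturbation to a target scale is part of the variance summation method of [K] and [K-K]. The product structure in Lemma 8 is of the kind used in [B-D]. The averaging in Lemma 9 goes back to Kaufman's proof of Marstrand's theorem [Ka]. Algom, Rodriguez Hertz and Wang [A-RH-W] combine such averaging with $L^1$ bounds on Littlewood--Paley pieces to treat convolutions and projections of fractal measures.

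\section{Random products and two unipotent matrices}

Fix $\vartheta>0$ such that $\PP[|V_1-V_2|\ge\vartheta]\ge\vartheta$. Unless indicated otherwise, the constants $c,C$ and those implicit in $\lesssim$, $\asymp$, $O(\cdot)$ depend only on $\vartheta$. Throughout, $\lambda$ is small and $|E|\le2+2\lambda$. Put $G=SL_2(\R)$ and
\[
g(v)=\begin{pmatrix}E-\lambda v&-1\\1&0\end{pmatrix},\qquad X_n=g(V_1)\cdots g(V_n).
\]
Let $\mu^n$ be the law of $X_n$, and $\mu=\mu^1$. We identify the projective line with $\T=\R/\pi\Z$ through $e_\theta=(\cos\theta,\sin\theta)$. By Furstenberg's theorem (see [B-L]) there is a unique $\mu$-stationary probability measure $\nu=\nu_E$ on $\T$, and it has no atoms. Optional stopping gives
\begin{equation}\label{stop}
\nu=\EE\,(X_\tau)_*\nu\quad\text{for every a.s.\ finite stopping time }\tau .
\end{equation}

The singular value decomposition of $g\in G$ reads $g=\pm\|g\|e_ae_b^\top+O(\|g\|^{-1})$, with angles $a=a(g)$, $b=b(g)$. The action of $g$ on $\T$ satisfies
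\begin{equation}\label{svd}
\begin{gathered}
\tan(g\theta-a)=\|g\|^{-2}\tan(\theta-b),\qquad g'(\theta)=|ge_\theta|^{-2},\\
|ge_\theta|\ge\|g\|\,|\cos(\theta-b)|,\qquad |g''(\theta)/g'(\theta)|\le2/|\cos(\theta-b)|.
\end{gathered}
\end{equation}
Every product $X$ of at most $n$ matrices $g(v)$, $|v|\le1$, obeys
\begin{equation}\label{norm}
\|X\|^2\lesssim\lambda^{-1}e^{C\sqrt\lambda\,n}.
\end{equation}
Indeed, $\|g(v)-g_0\|\le3\lambda$, where $g_0$ is a free transfer matrix with energy in $[-2,2]$, so that $\|g_0^j\|\lesssim j+1$. The norm $|x|_*=\sup_{j\ge0}e^{-\sqrt\lambda j}|g_0^jx|$ then satisfies $|x|\le|x|_*\lesssim\lambda^{-1/2}|x|$ and $|g(v)x|_*\le e^{C\sqrt\lambda}|x|_*$.

Write
\[
u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad l(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
A pair $u=u(t_1)$, $l=l(t_2)$ is \emph{admissible} if $t_1,t_2\in[\vartheta\lambda,2\lambda]$. Given a unitary representation $\Pi$ and a pair $u,l$, let
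\[
\cE(f)=\max\big(\|\Pi(u)f-f\|,\ \|\Pi(l)f-f\|\big).
\]
An \emph{$n$-average} of a vector $f_0$ is a convex combination of at most $2^n$ vectors $\Pi(X)f_0$, with each $X$ as in \eqref{norm}.

\begin{lemma}
Let $0<\alpha\le1$ and $\varepsilon\ge0$. Suppose that $\cE(f)\ge\alpha\|f\|$ for every admissible pair and every $n$-average $f$ of $f_0$ with $\|f\|\ge\varepsilon$. Then
\[
\|\Pi(\mu^n)f_0\|\le\varepsilon+Ce^{-c\alpha^2n}\|f_0\|.
\]
\end{lemma}

\begin{proof}
Generate $V_j$ by drawing two independent samples, ordered as $v_j\ge v_j'$, and choosing one of them with a fair coin. Given the samples, $\Pi(\mu^n)$ is replaced by $P_1\cdots P_n$, where $P_j=\frac12\big(\Pi(g(v_j))+\Pi(g(v_j'))\big)$. If $t=\lambda(v-v')$, then $g(v')=u(t)g(v)=g(v)l(-t)$. Hence, with probability at least $\vartheta^2$,
\[
P_jP_{j+1}=\Pi(g(v_j))\,\frac{1+\Pi(l)^{-1}}2\,\frac{1+\Pi(u)}2\,\Pi(g(v_{j+1}))
\]
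with an admissible pair. For a vector $f$, put $f_1=\frac12(1+\Pi(u))f$, $x=\|\Pi(u)f-f\|$ and $y=\|\Pi(l)f_1-f_1\|$. Then $x+y\ge\cE(f)$, so
\[
\big\|\tfrac12(1+\Pi(l)^{-1})f_1\big\|^2=\|f\|^2-\tfrac14(x^2+y^2)\le\|f\|^2-\tfrac18\cE(f)^2 .
\]
Each such double step therefore multiplies the norm by at most $1-\alpha^2/16$, unless the norm is already below $\varepsilon$. Split the product into $\lfloor n/2\rfloor$ double steps and average over the samples.
\end{proof}

\begin{lemma}
{\rm(i)} In the left regular representation on $L^2(G)$, every admissible pair satisfies $\cE(f)\ge c\lambda\|f\|$.

{\rm(ii)} Let $s\ne0$ be algebraic, $u=u(s)$ and $l=l(s)$. In the regular representation on $\ell^2(\langle u,l\rangle)$ we have $\cE(f)\ge\|f\|/60$.
\end{lemma}

\begin{proof}
Let $u=u(t_1)$ and $l=l(t_2)$ have entries in a field with an absolute value. Suppose that $|jt_i|>2$ for $j=k,2k$ and $i=1,2$; in the non-archimedean case $|jt_i|>1$ suffices. In the projective line let $\Omega_+=\{[x:y]:|x|>|y|\}$, and let $\Omega_-$ be its complement. Then $u^j\Omega_-\subset\Omega_+$ and $l^j\Omega_+\subset\Omega_-$ for $j=k,2k$. So $\Omega_-,u^k\Omega_-,u^{2k}\Omega_-$ are disjoint, and so are $\Omega_+,l^k\Omega_+,l^{2k}\Omega_+$.

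Take $\|f\|=1$ and let $m$ be the image of $|f|^2$ under $g\mapsto g[1:0]$. Applying $u^j$ or $l^j$ changes the $m$-measure of a set by at most $2j\cE(f)$. Thus $3m(\Omega_\pm)\le1+6k\cE(f)$, and adding these gives $\cE(f)\ge1/(12k)$.

For (i) use $\R$ and $k=\lceil3/(\vartheta\lambda)\rceil$. For (ii), the product formula in $\mathbb Q(s)$ excludes the possibility that $|s|<\frac12$ at all infinite places, $|s|\le2$ at all places above $2$, and $|s|\le1$ at all other places. So we may take either $k=5$ at an infinite place or $k=1$ at a finite place.
\end{proof}

Apply Lemmas 1 and 2(i) to the indicator of a fixed compact neighbourhood of the identity, and integrate over $\{\|g\|^2\le Ce^L\}$. This set has Haar measure $O(e^L)$, so
\begin{equation}\label{escape}
\PP[\|X_n\|^2\le e^L]\lesssim e^{L/2-c\lambda^2n}.
\end{equation}
In particular $\|X_n\|\to\infty$ almost surely.

\begin{lemma}
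There is $c_0>0$ such that, for all $n\ge1/\lambda$ and all matrices $g$,
\[
\PP[\|X_n-g\|\le e^{-n^4}]\le e^{-c_0n}.
\]
\end{lemma}

\begin{proof}
Fix an admissible pair. It is conjugate, by a diagonal matrix of bounded norm, to $u(t),l(t)$ with $t=\sqrt{t_1t_2}$. Let $m=C_1n$, where $C_1$ is a large integer chosen below. The entries of a word of length at most $m$ in $u(x)^{\pm1},l(x)^{\pm1}$ are polynomials in $\Z[x]$ of degree at most $m$, whose coefficients have $\ell^1$ norm at most $2^m$.

Consider the nonzero $P\in\Z[x]$ with $\deg P\le m$, $\|P\|_1\le2^{m+1}$ and $|P(t)|\le e^{-n^4/4}$. Each has an irreducible factor $Q$ with $|Q(t)|\le e^{-n^4/(4m)}$, and $\|Q\|_1\le2^{2m+1}$ by Mignotte's bound. Two non-proportional factors $Q_1,Q_2$ of this kind would give
\[
1\le|\operatorname{Res}(Q_1,Q_2)|\le e^{Cm^2}\big(|Q_1(t)|+|Q_2(t)|\big)<1 .
\]
Also $Q\ne\pm x$, because $t\ge\vartheta/n$. Hence all these $P$ vanish at one algebraic number $s\ne0$. (If there is no such $P$, take $s=1$.) Consequently, words of length at most $m$ whose values at $t$ are within $e^{-n^4/4}$ have the same value at $s$.

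Let $\eta=\frac12\delta_1+\frac18(\delta_u+\delta_{u^{-1}}+\delta_l+\delta_{l^{-1}})$. In any unitary representation $\Pi(\eta)\ge0$ and
\begin{equation}\label{dir}
\tfrac18\cE(f)^2\le\langle(1-\Pi(\eta))f,f\rangle\le\tfrac14\cE(f)^2 .
\end{equation}
By Lemma 2(ii), the corresponding walk at the parameter $s$ has atoms of mass at most $e^{-cm}$ at time $m$. Therefore $\eta^{*m}$ gives mass at most $e^{-cm}$ to every subset of $G$ of diameter at most $e^{-n^4/3}$.

Now let $f_0\in L^2(G)$ be the normalized indicator of $U=\{h:\|h-1\|\le e^{-n^4/2}\}$. An $n$-average $f$ of $f_0$ is supported on a union $\Omega$ of at most $2^n$ sets $wU$ with $\|w\|\le C^n$. For $x\in\Omega$, the set $\{h:hx\in\Omega\}$ is a union of at most $2^n$ sets of diameter at most $e^{-n^4/3}$. Schur's test gives
\[
\langle\Pi(\eta)^mf,f\rangle\le2^ne^{-cm}\|f\|^2\le e^{-cm/2}\|f\|^2
\]
if $C_1$ is large. By Jensen's inequality $\langle\Pi(\eta)f,f\rangle\le e^{-c/2}\|f\|^2$, so $\cE(f)\gtrsim\|f\|$ by \eqref{dir}. Lemma 1 now yields $\|\Pi(\mu^n)f_0\|\lesssim e^{-cn}$.

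Finally, suppose the ball in the statement has mass $q>0$, and let $w\in\operatorname{supp}\mu^n$ lie in it. Then $(\Pi(\mu^n)f_0)(wh)\ge q|U|^{-1/2}$ whenever $\|h-1\|\le\frac12e^{-n^4/2}$. Hence $q\lesssim e^{-cn}$.
\end{proof}

\section{The first scales}

From now on we fix $K\ge2000$ and take $\lambda$ small in terms of $K$. We begin with a version of the Solovay--Kitaev construction.

\begin{lemma}
For every admissible pair and every $h\in G$ with $\|h-1\|\le\lambda^{16}$, there is a word $w$ in $u^{\pm1},l^{\pm1}$ of length at most $\lambda^{-1/6}$ such that $\|w^{-1}h-1\|\le\lambda^{24K}$.
\end{lemma}

\begin{proof}
Let $\mathsf e,\mathsf f,\mathsf h$ be the standard basis of $\mathfrak{sl}_2$. Form iterated commutators of $j$ elements $u^{n_i}$ or $l^{n_i}$, with $1\le n_i\le\lambda^{-1/7}$. Use the identity $xyx^{-1}y^{-1}=1+(xy-yx)x^{-1}y^{-1}$ and the relations $[\mathsf e,\mathsf f]=\mathsf h$, $[\mathsf h,\mathsf e]=2\mathsf e$, $[\mathsf h,\mathsf f]=-2\mathsf f$. We obtain words of length $O_j(\lambda^{-1/7})$ equal to
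\[
1+\delta'\,(Z+o(1)),\qquad \delta'\asymp_j\lambda^jn_1\cdots n_j ,
\]
as $\lambda\to0$. Here $Z$ can be either $\mathsf e$ or $\mathsf f$ for odd $j$, and $Z=\mathsf h$ for even $j$. Varying the $n_i$, we attain every size in $[C_j\lambda^j,c_j\lambda^{6j/7}]$ up to a factor $2$. The ranges for $j$ and $j+2$ overlap when $j\ge13$.

So for each $\delta\in[\lambda^{24K},\lambda^{16}]$ and each of the three directions, there is such a word of length $O_K(\lambda^{-1/7})$ with $\delta/200\le\delta'\le\delta/50$. If $\|h-1\|=\delta$, a product $w$ of boundedly many of these words and their inverses satisfies $\|w^{-1}h-1\|\le\delta/2$. Repeat this $O(K\log\frac1\lambda)$ times.
\end{proof}

\begin{lemma}
Let $\chi_m(\theta)=e^{2im\theta}$. If $\lambda^{-20}\le|m|\le\lambda^{-K}$, then $|\int\chi_m\,d\nu|\le\lambda^{3K}$.
\end{lemma}

\begin{proof}
We may assume $m>0$. The Dirichlet norm $\|f\|^2=\sum_j|j||\hat f(j)|^2$ on functions modulo constants is invariant under M\"obius maps. Let $J$ be the matrix exchanging the two coordinates. Since $Jg(v)^{-1}J=g(v)$, the formula $\Pi(g)f=f\circ(Jg^{-1}J)$ defines a unitary representation with $\Pi(g(v))f=f\circ g(v)$. Rotations act by rotations.

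Take $n=\lfloor\lambda^{-1/2}\rfloor$, and let $f$ be an $n$-average of $\chi_m$. By \eqref{norm}, $f$ is an average of functions $\chi_m\circ g$ with $\|g\|^2\lesssim1/\lambda$. In particular $\|f\|_{C^3}\le\lambda^{-4K}$. In the variable $z=e^{2i\theta}$ we have $\chi_m\circ g=\beta(z)^m$, where $\beta$ is an automorphism of the disc and
\[
1-|\beta(z)|^2=(1-|z|^2)|\beta'(z)|\gtrsim\lambda(1-|z|^2).
\]
Cauchy's estimate on $|z|=e^{-\lambda}$ gives
\begin{equation}\label{low}
|\hat f(j)|\le e^{-c\lambda^2m}\quad(0\le j\le\lambda^2m),\qquad \hat f(j)=0\quad(j<0).
\end{equation}
Averaging over the rotations $R_\theta$ with $|\theta|\le10/(\lambda^2m)$ multiplies each coefficient with $j>\lambda^2m$ by a number of modulus at most $\frac12$. Lemma 4 applies to all these rotations. Since $\|\Pi(h)f-f\|\lesssim\|h-1\|\,\|f\|_{C^2}$ for $h$ near the identity, we get
\[
\|f\|\lesssim\sup_\theta\|\Pi(R_\theta)f-f\|+\lambda^{20K}\lesssim\lambda^{-1/6}\cE(f)+\lambda^{20K}.
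\]
Thus Lemma 1 applies with $\alpha=c\lambda^{1/6}$ and $\varepsilon=C\lambda^{20K}$. It shows that $F=\Pi(\mu^n)\chi_m$ has $\|F\|\lesssim\lambda^{20K}$.

The function $F$ also satisfies \eqref{low} and the $C^3$ bound. Splitting its Fourier series at $j=\lambda^{-8K}$ gives $\|F\|_\infty\lesssim\lambda^{12K}$. By stationarity $\int\chi_m\,d\nu=\int F\,d\nu$.
\end{proof}

Fix a smooth even function $k\ge0$ supported in $[-1,1]$, with integral $1$. Set
\[
k_T(x)=e^Tk(e^Tx),\qquad\psi_T=k_{T+1}-k_T,\qquad T_0=\lceil\tfrac K2\log\tfrac1\lambda\rceil .
\]
Moving a unit mass a distance $d$ changes its convolution with $\psi_T$ by $O(e^Td)$ in $L^1$.

\begin{lemma}
We have
\begin{align}
\nu(I)&\lesssim\lambda^{-20}|I|&&\text{for all arcs with }|I|\ge\lambda^K,\label{frost}\\
\|\nu*\psi_T\|_1&\le\lambda^{K/10}&&\text{for all }T\ge T_0.\label{base}
\end{align}
\end{lemma}

\begin{proof}
Let $\rho_0$ be the Fej\'er mean of $\nu$ of order $\lfloor\lambda^{-K}\rfloor$. By Lemma 5, $\|\rho_0\|_\infty\lesssim\lambda^{-20}$ and $\|\rho_0'\|_\infty\lesssim\lambda^{-40}$. The first bound and the positivity of the Fej\'er kernel give \eqref{frost}. Moreover, we can couple $\theta$ of law $\nu$ and $\theta'$ of law $\rho_0\,d\theta$ so that $\EE|\theta-\theta'|\le\lambda^{K-1}$.

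Let $X$ be the walk stopped when first $\|X_n\|^2\ge e^{T-T_0}$, so that $\|X\|^2\asymp e^{T-T_0}$. By \eqref{stop}, it suffices to bound $\|(X_*\nu)*\psi_T\|_1$ for each value of $X$. The function $(X^{-1})'$ has integral $\pi$ and total variation at most $2\|X\|^2$. Hence the density of $X_*(\rho_0\,d\theta)$ has total variation $O(\lambda^{-40}\|X\|^2)$, and its convolution with $\psi_T$ has $L^1$ norm $O(\lambda^{K/2-40})$.

Outside an event of probability $O(\lambda^{K/8-20})$, we have $|\cos(\theta-b(X))|\ge\lambda^{K/8}$ and $|\theta-\theta'|\le\frac12\lambda^{K/8}$. Then \eqref{svd} gives $e^T|X\theta-X\theta'|\lesssim\lambda^{-3K/4}|\theta-\theta'|$. Altogether
\[
\|(X_*\nu)*\psi_T\|_1\lesssim\lambda^{K/2-40}+\lambda^{K/8-20}+\lambda^{K/4-1},
\]
which implies \eqref{base}.
\end{proof}

\section{From $L^1$ bounds to $L^p$ bounds}

For an integer $T\ge T_0$, our induction hypothesis is
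\begin{equation}\label{hyp}
\sum_{T_0\le j<T}\|\nu*\psi_j\|_1\le\varepsilon:=\lambda^{K/20}.
\end{equation}
Let $M_T(\theta)$ be the supremum of $\nu(I)/|I|$ over open arcs $I\ni\theta$ with $|I|\ge e^{-T}$. Stationarity will transfer \eqref{hyp} to every arc, after which a standard level set argument (compare [C-P]) applies.

\begin{lemma}
Assume \eqref{hyp}. If $2\le p\le K/1000$, then $\|M_T\|_p\lesssim\lambda^{-41}$.
\end{lemma}

\begin{proof}
Call a set \emph{thick} if it is a finite union of arcs of length at least $e^{-T}$. By \eqref{frost}, $\nu*k_{T_0}\lesssim\lambda^{-20}$. Integrating $\nu*k_T$ over the $e^{-T}$-neighbourhood of a thick set $U$ gives
\begin{equation}\label{global}
\nu(U)\le C\lambda^{-20}|U|+\varepsilon .
\end{equation}
We claim that, for an arc $I$ with $e^{-T}\le|I|\le\frac1{10}$ and a thick set $U\subset I$,
\begin{equation}\label{local}
\nu(U)\le\Big(C\lambda^{-41}\frac{|U|}{|I|}+2\varepsilon\Big)\nu(3I).
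\end{equation}

Let $\tau$ be the first $n$ with $\sup_I(X_n^{-1})'\ge\lambda^{-21}/|I|$. If $\tau=\infty$, then $|X_n^{-1}I|\to0$, by \eqref{svd} and because $\|X_n\|\to\infty$. Since $\nu$ has no atoms, \eqref{stop} applied to $\min(\tau,n)$ gives in the limit
\[
\nu(U)=\EE\big[1_{\tau<\infty}\,\nu(X_\tau^{-1}U)\big].
\]
Suppose $\tau<\infty$ and write $X=X_\tau$. On $I$ we have $(X^{-1})'\lesssim\lambda^{-21}/|I|$. So $X^{-1}U$ lies in a thick set of measure $O(\lambda^{-21}|U|/|I|)$, to which \eqref{global} applies.

It remains to check that $\PP[\tau<\infty]\le2\nu(3I)$. There is $\theta_0$ with $X\theta_0\in\bar I$ and $|Xe_{\theta_0}|^2\ge\lambda^{-21}/|I|$. For any $\theta$,
\[
|\sin(X\theta-X\theta_0)|\le\frac1{|Xe_\theta||Xe_{\theta_0}|}\le\frac{\lambda^{21}|I|}{|\cos(\theta-b(X))|}.
\]
Thus $X\theta\in3I$ for all $\theta$ outside an arc of length $O(\lambda^{21})$. By \eqref{frost}, $\nu(X^{-1}(3I))\ge\frac12$. Optional stopping gives the required bound, and \eqref{local} follows.

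Let $\Omega_t=\{M_T>t\}$ with $t\ge20$, so that $|\Omega_t|\le2/t\le\frac1{10}$. Let $I$ be a component of $\Omega_t$. Its endpoints are not in $\Omega_t$, whence $\nu(3I)\le3t|I|$. For $\Lambda>1$, the set $\Omega_{\Lambda t}\cap I$ is a union of arcs $I'\subset I$ with $|I'|\ge e^{-T}$ and $\nu(I')>\Lambda t|I'|$. A finite union $U$ of such arcs has a subcover of multiplicity at most $2$. So by \eqref{local},
\[
\tfrac12\Lambda t|U|\le\nu(U)\le3Ct\lambda^{-41}|U|+6\varepsilon t|I| .
\]
Choosing $\Lambda=C'\lambda^{-41}$ with $C'$ large gives $|U|\le\varepsilon|I|$. Hence $|\Omega_{\Lambda t}|\le\varepsilon|\Omega_t|$. Since $\varepsilon\Lambda^p\le\frac12$, summing over $t=20\Lambda^j$, $j\ge0$, proves the lemma.
\end{proof}

\section{Smoothing by a window of scales}

In this section $T\ge\lambda^{-9}$ and \eqref{hyp} is assumed. We write $x\ls y$ for $x\le T^Cy$. Lemma 7 with $p=2$ gives, for $r,|I|\ge e^{-T}$,
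\begin{equation}\label{L2}
(\nu\times\nu)[|\theta-\theta'|\le r]\ls r,\qquad\nu(I)\ls|I|^{1/2}.
\end{equation}
Let $\tilde\nu$ be the image of $\nu$ under $\theta\mapsto-\theta$. For any fixed $n$ and any arc with $|I|\ge\lambda^{-21}e^{-\ell}$,
\begin{equation}\label{ends}
\begin{aligned}
\PP[\|X_n\|^2\ge e^\ell,\ a(X_n)\in I]&\le2\nu(3I),\\
\PP[\|X_n\|^2\ge e^\ell,\ b(X_n)\in I]&\le2\tilde\nu(3I).
\end{aligned}
\end{equation}
Indeed, on the first event $\nu(X_n^{-1}(3I))\ge\frac12$, by \eqref{svd} and \eqref{frost}. The second bound follows because $g(v)^\top$ is the conjugate of $g(v)$ by $\operatorname{diag}(1,-1)$.

We first show that the norm of a stopped product is well distributed at exponentially small scales, jointly with its two singular directions.

\begin{lemma}
Let $T^{1/10}\le L\le T$ and $\delta=e^{-L/100}$. Let $Y$ be the walk stopped when first $\|X_n\|^2\ge e^L$, and put $s(Y)=\log\|Y\|^2\in[L,L+C]$. There is an event $\mathcal G$ with $\PP[\mathcal G^c]\ls\delta$ such that, for all intervals $I_1,I_2,I_3$ of length $\delta$,
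\[
\PP[\mathcal G,\ a(Y)\in I_1,\ b(Y)\in I_2,\ s(Y)\in I_3]\ls\delta\,\nu(9I_1)\,\tilde\nu(9I_2).
\]
\end{lemma}

\begin{proof}
By \eqref{escape}, the stopping time is at most $T^2$, except with probability $e^{-T}$. Cut $Y=Y_1\cdots Y_7$ at the times when $\|X_n\|^2$ first reaches $e^{iL/7}$. Then $\|Y_i\|^2\ge ce^{L/7}$. Put
\[
\omega_i=|\cos(b(Y_i)-a(Y_{i+1}))|\qquad(1\le i\le6).
\]
Let $\mathcal G$ be the event that the stopping time is at most $T^2$ and all $\omega_i\ge\delta$.

There are at most $T^{14}$ possibilities for the lengths of the $Y_i$. By a union bound, it suffices to estimate probabilities for \emph{independent products $Y_i$ of prescribed lengths}, restricted to the event that all $\|Y_i\|^2\ge ce^{L/7}$. By \eqref{ends}, the restricted laws of $a(Y_i)$ and $b(Y_i)$ satisfy \eqref{L2} down to the scale $e^{-L/8}$. Cauchy--Schwarz then gives
\begin{equation}\label{align}
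\PP[\omega_i\le r]\ls r\qquad(r\ge e^{-L/8}).
\end{equation}
In particular $\PP[\mathcal G^c]\ls\delta$.

Multiply out the singular value decompositions of the $Y_i$. When all $\omega_i\ge\delta$, the product of the rank one terms approximates $Y$ with relative error $O(\delta^{-6}e^{-L/7})=o(\delta)$. So $a(Y)$, $b(Y)$, $s(Y)$ are within $o(\delta)$ of $a(Y_1)$, $b(Y_7)$ and
\[
\Sigma=2\sum_{i=1}^7\log\|Y_i\|+2\sum_{i=1}^6\log\omega_i .
\]
Fix $Y_1,Y_4,Y_7$, and discard the event that some $\omega_i$ vanishes. Up to a constant, $\Sigma$ is a sum of two independent terms. The first has the form $F(Y_2)+F'(Y_3)+2\log\omega_2$, and the second is the analogous function of $Y_5,Y_6$. The Fourier transform of the restricted law of either term is an integral
\begin{equation}\label{bil}
\iint|\cos(\theta-\theta')|^{2i\xi}\,dm(\theta)\,dm'(\theta').
\end{equation}
Here $m,m'$ are complex measures depending on $\xi$, and they are dominated by the restricted laws of $b(Y_2),a(Y_3)$, respectively $b(Y_5),a(Y_6)$.

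Replace $m,m'$ by their convolutions with $k_{L/8}$. Using \eqref{align} with $r=e^{-L/16}$, we see that \eqref{bil} changes by $\ls(1+|\xi|)e^{-L/16}$. The smoothed measures have $L^2$ norm $\ls1$. The Fourier coefficients of $|\cos\theta|^{2i\xi}$ are $O((1+|\xi|)^{-1/2})$, by van der Corput's lemma, since $|(\log\cos\theta)''|\ge1$. Hence \eqref{bil} is $\ls(1+|\xi|)^{-1/2}$ in modulus for $|\xi|\le1/\delta$.

The usual Fej\'er kernel (Esseen) inequality now bounds the conditional probability that $\Sigma\in3I_3$ by
\[
\ls\delta\int_{|\xi|\le1/\delta}\frac{d\xi}{1+|\xi|}\ls\delta .
\]
Integrate over $Y_1,Y_4,Y_7$ subject to $a(Y_1)\in3I_1$ and $b(Y_7)\in3I_2$, and apply \eqref{ends}.
\end{proof}

Set $\gamma=10^{-3}$ and $\kappa=10^{-5}$. The next lemma is the main step of the proof.

\begin{lemma}
Let $2T^{1/10}\le D\le T/2$ and $0\le w\le\kappa D/4$. Let $\eta$ be a measure on $G$ of mass at most $1$. Assume that its support has diameter $O(e^{-D})$ and consists of matrices with $\|B\|^2\le e^{\kappa D}$, and that
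\begin{equation}\label{coll}
(\eta\times\eta)[\|B-B'\|\le e^{-(1+\gamma)D}]\lesssim e^{-2w}.
\end{equation}
Let $X\in G$ satisfy $\|X\|^2=e^{T-R}$, where $(1+2\gamma)D\le R\le(1+\frac52\gamma)D$. Then
\[
\Big\|\psi_T*\int(XB)_*\nu\,d\eta(B)\Big\|_1\ls e^{-w/2}.
\]
\end{lemma}

\begin{proof}
Take $L=(1-\gamma)D$, with $Y$ and $\delta$ as in Lemma 8. Fix $B_0\in\operatorname{supp}\eta$ and write $XB=hZ$, where $h=XB_0$ and $Z=B_0^{-1}B$. Then $\|Z-1\|\lesssim e^{-L}$ and $|\log\|h\|^2-(T-R)|\le\kappa D$. By \eqref{stop}, the norm to be estimated is at most $\EE N(Y)$, where
\[
N(Y)=\Big\|\psi_T*\int(hZY)_*\nu\,d\eta\Big\|_1\lesssim1 .
\]

\emph{Step 1: linearization.} Call $a\in\T$ \emph{regular} if $|\cos(a-b(h))|\ge e^{-\kappa D}$. For regular $a$, put $\alpha=h'(a)$ and $r=e^{-T}/\alpha$. By \eqref{svd},
\begin{equation}\label{r}
e^{-R-3\kappa D}\le r\le e^{-R+\kappa D}.
\end{equation}
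Let $(a,b,s)$ be within $10\delta$ of $(a(Y),b(Y),s(Y))$, with $a$ regular. Write $\beta_Z=Za-a$, a real number of size $O(e^{-L})$, and $y=\tan(\theta-b)$.

If $|y|\le e^w$, then \eqref{svd} gives $Y\theta=a(Y)+e^{-s}y+O(\delta e^{-L+2w})$. The map $Z$ is within $O(e^{-L})$ of the identity in $C^1$, so $ZY\theta=Y\theta+\beta_Z+O(\delta e^{-L})$. On the $O(\delta)$-neighbourhood of $a$ we have $h'=\alpha(1+O(\delta e^{\kappa D}))$. Therefore
\[
hZY\theta=h(a(Y))+\alpha\,(\beta_Z+e^{-s}y)+O(\alpha\delta e^{-L+2\kappa D}).
\]
Since $R-1.01L+5\kappa D\le-D/200$, the error is $O(e^{-T-D/200})$. By \eqref{L2}, the set $|y|>e^w$ has $\nu$-measure $\ls e^{-w/2}$.

Let $\eta_a$ be the image of $\eta$ under $B\mapsto\beta_Z$. Let $\nu_b$ be the image of $\nu$ under $\theta\mapsto y$, restricted to $|y|\le e^w$. Let $\sigma_{a,b,s}$ be the image of $\eta_a\times\nu_b$ under $(\beta,y)\mapsto\beta+e^{-s}y$, and define
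\[
\Phi(a,b,s)=\|r^{-1}\psi_0(\cdot/r)*\sigma_{a,b,s}\|_{L^1(\R)} .
\]
After rescaling by $\alpha$, we have shown that $N(Y)\ls\Phi(a,b,s)+e^{-w/2}$.

Cover the range of $(a(Y),b(Y),s(Y))$ by boxes $I_1\times I_2\times I_3$ of side $\delta$, with bounded overlap. By Lemma 8 and \eqref{L2}, the boxes for which $9I_1$ contains a non-regular point have total probability $\ls e^{-\kappa D/2}$. For each of the other boxes, bound $N(Y)$ using the infimum of $\Phi$ over $9I_1\times9I_2\times I_3$, and apply Lemma 8. This gives
\begin{equation}\label{red}
\EE N(Y)\ls e^{-w/2}+\int_{a\text{ regular}}\int_\T\int_L^{L+C}\Phi(a,b,s)\,ds\,d\tilde\nu(b)\,d\nu(a).
\end{equation}

\emph{Step 2: averaging over the dilation.} The function defining $\Phi$ is supported in an interval of length $O(e^{-L+w})$. By Cauchy--Schwarz and Plancherel,
\[
\Phi^2\lesssim e^{-L+w}\int|\hat\psi_0(r\xi)|^2\,|\hat\eta_a(\xi)|^2\,|\hat\nu_b(e^{-s}\xi)|^2\,d\xi .
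\]
The map $\theta\mapsto y$ does not decrease distances. So for every $W>0$, \eqref{L2} implies
\[
\int_{|\zeta|\le W}|\hat\nu_b(\zeta)|^2d\zeta\lesssim W\,(\nu_b\times\nu_b)[|y-y'|\le1/W]\ls1+We^{-T}.
\]
Taking $W=e^{-L}|\xi|$ and using $r\ge e^{-T}$, we get
\[
\int_L^{L+C}|\hat\nu_b(e^{-s}\xi)|^2\,ds\ls e^L\,\frac{1+r|\xi|}{|\xi|}.
\]
Since $\psi_0$ is a Schwartz function of mean zero, $|\hat\psi_0(x)|^2(1+|x|)/|x|\lesssim(1+x^2)^{-1}$. Hence
\begin{equation}\label{energy}
\int_L^{L+C}\Phi^2\,ds\ls e^w\int\frac{r\,|\hat\eta_a(\xi)|^2}{1+r^2\xi^2}\,d\xi
=\pi e^w\iint e^{-|\beta_Z-\beta_{Z'}|/r}\,d\eta(B)\,d\eta(B').
\end{equation}

\emph{Step 3: averaging over $a$.} The pairs counted in \eqref{coll} contribute $O(e^{-2w})$ to the last double integral. For any other pair, $S=B'^{-1}B$ satisfies
\[
e^{-(1+\gamma+\kappa)D}\le\|S-1\|\lesssim e^{-L},\qquad|\beta_Z-\beta_{Z'}|\asymp|e_a\wedge Se_a| .
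\]
Because $S\in G$ is close to the identity, the quadratic form $x\mapsto x\wedge Sx$ has norm comparable to $\|S-1\|$. So $|e_a\wedge Se_a|\ge e^{-2\kappa D}\|S-1\|$ for $a$ outside at most two arcs of length $O(e^{-\kappa D})$. These arcs have $\nu$-measure $\ls e^{-\kappa D/2}$. For regular $a$ outside them, \eqref{r} gives $|\beta_Z-\beta_{Z'}|/r\gtrsim e^{(\gamma-4\kappa)D}$.

The integral of \eqref{energy} over regular $a$ is therefore $\ls e^w(e^{-2w}+e^{-\kappa D/2})\lesssim e^{-w}$. Apply Cauchy--Schwarz in \eqref{red} to finish the proof.
\end{proof}

\section{Absolute continuity of the Furstenberg measure}

It remains to find, inside the random product, a block to which Lemma 9 applies.

\begin{lemma}
If $T\ge\lambda^{-9}$ and \eqref{hyp} holds, then
\[
\|\nu*\psi_T\|_1\lesssim T^{-c/\sqrt\lambda}+e^{-T^{1/20}}.
\]
\end{lemma}

\begin{proof}
Put $D_j=(1+\gamma)^j$. Let $\mathcal Q_j$ be the partition of the space of $2\times2$ matrices into dyadic cubes with side in $(\frac12e^{-D_j},e^{-D_j}]$. These partitions are nested. Below, $n$ runs over the powers of $2$ in $[T^{1/9},T^{1/6}]$. There are $\gtrsim\log T$ of them, and each satisfies $n\ge1/\lambda$. So \eqref{norm} gives
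\begin{equation}\label{block}
\|B\|^2\le e^{C\sqrt\lambda\,n}\qquad(B\in\operatorname{supp}\mu^n).
\end{equation}

\emph{Finding windows.} Fix $n$. Let $m_j(B)$ be the $\mu^n$-measure of the cube of $\mathcal Q_j$ containing $B$. Put $c_1=c_0/20$. Let $j_0$ be the largest $j$ with $D_j\le c_1n$, and $j_1$ the smallest $j$ with $D_j\ge2n^4$.

By \eqref{block}, at most $e^{5c_1n}$ cubes of $\mathcal Q_{j_0}$ meet $\operatorname{supp}\mu^n$. So $m_{j_0}(B)\ge e^{-6c_1n}$ with probability at least $\frac12$. By Lemma 3, $m_{j_1}(B)\le e^{-20c_1n}$ for all $B$. For $j_0\le j<j_1$ define
\[
\mathcal C_{n,j}=\{B:\ m_{j+1}(B)\le e^{-\sqrt n}\,m_j(B)\},\qquad p_{n,j}=\mu^n(\mathcal C_{n,j}),
\]
and put $p_{n,j}=0$ for other $j$. Since $j_1-j_0\lesssim\log n$, we conclude that
\begin{equation}\label{half}
\sum_jp_{n,j}\ge\tfrac12 .
\end{equation}

Let $j_0\le j<j_1$, and let $Q\in\mathcal Q_j$ have positive measure. Consider $\eta=\mu^n|_{Q\cap\mathcal C_{n,j}}/\mu^n(Q)$. It gives mass at most $e^{-\sqrt n}$ to each cube of $\mathcal Q_{j+1}$. As $c_1n/2\le D_j\le2n^4$ and $\lambda$ is small, $\eta$ satisfies the hypotheses of Lemma 9 with $D=D_j$ and $w=\sqrt n/2$. Set
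\[
R(X)=T-\log\|X\|^2,\qquad\mathcal Z_j=[(1+2\gamma)D_j,\ (1+\tfrac52\gamma)D_j].
\]
The intervals $\mathcal Z_j$ are disjoint. Summing over $Q$ with the weights $\mu^n(Q)$, we obtain
\begin{equation}\label{succ}
\Big\|\psi_T*\int_{\mathcal C_{n,j}}(XB)_*\nu\,d\mu^n(B)\Big\|_1\ls e^{-\sqrt n/4}\qquad\text{whenever }R(X)\in\mathcal Z_j .
\end{equation}

\emph{Placing the blocks.} Keep only those $j$ for which some $p_{n,j}$ is positive. For each of them choose $n_j$ maximizing $p_{n,j}/n$, and write $p_j=p_{n_j,j}$. Only powers of two $n\le2D_j/c_1$ have $p_{n,j}>0$. Therefore $\sum_np_{n,j}\lesssim p_jD_j/n_j$. Summing \eqref{half} over $n$ gives
\begin{equation}\label{many}
\sum_jp_jD_j/n_j\gtrsim\log T .
\end{equation}
Let $N_j=\lfloor c_2D_j/(\sqrt\lambda\,n_j)\rfloor$, with $c_2$ a small constant. Since $D_j/n_j\ge c_1/2$, we have $N_j\gtrsim D_j/(\sqrt\lambda\,n_j)$.

Now run the walk, starting from $R=T$, and treat the indices $j$ in decreasing order. For each $j$, wait until $R$ first falls below the midpoint of $\mathcal Z_j$. Then read $N_j$ consecutive blocks of $n_j$ matrices. By \eqref{block} and the choice of $c_2$, $R$ stays in $\mathcal Z_j$ while these blocks are read. Call a block a \emph{success} if its product lies in $\mathcal C_{n_j,j}$. Stop at the end of the first success, or at the end of the last block if there is no success.

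This defines an a.s.\ finite stopping time. Each block is independent of what precedes it. By \eqref{many}, the probability of no success is
\[
\prod_j(1-p_j)^{N_j}\le T^{-c/\sqrt\lambda}.
\]
By \eqref{stop}, $\nu$ is the sum of a measure of this mass and of one term for each block. That term is an integral, over pasts $X$ containing no success, of the measure in \eqref{succ}. There are $\sum_jN_j\ls1$ blocks, and $\sqrt{n_j}\ge T^{1/18}$. The lemma follows.
\end{proof}

We can now close the induction.

\begin{theorem}
Let $2\le p<\infty$ and $A\ge1$. There is $\lambda_0=\lambda_0(\vartheta,p,A)>0$ such that, for $0<\lambda<\lambda_0$ and $|E|\le2+2\lambda$, the Furstenberg measure $\nu_E$ has a density $\rho_E$. It satisfies
\[
\|\rho_E\|_p\lesssim\lambda^{-41},\qquad\|\rho_E-\rho_E*k_T\|_1\le T^{-A}\quad\text{for all integers }T\ge\lambda^{-9}.
\]
\end{theorem}

\begin{proof}
Take $K=1000p$. By \eqref{base}, the terms of \eqref{hyp} with $j<\lambda^{-9}$ add up to at most $\varepsilon/2$. Suppose that \eqref{hyp} holds for some $T\ge\lambda^{-9}$. If $\lambda_0$ is small enough, Lemma 10 gives $\|\nu*\psi_T\|_1\le T^{-A-K}$. The sum of these bounds over all $T\ge\lambda^{-9}$ is less than $\varepsilon/2$. By induction, \eqref{hyp} holds for every $T$.

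Thus $\nu*k_T$ converges in $L^1$, at the stated rate. Since $\nu*k_T\lesssim M_T$, Lemma 7 and Fatou's lemma give the $L^p$ bound.
\end{proof}

\section{The density of states}

Take $\lambda$ so small that Theorem 1 holds with $p=4$ and with $3A$ in place of $A$, where $A\ge2$. Let
\[
f_E(y)=\frac{\rho_E(\arctan y)}{1+y^2}
\]
be the density of $\tan\theta$ under $\nu_E$. The map $\rho_E\mapsto f_E$ is a contraction from $L^2(\T)$ to $L^2(\R)$. Hence $f_E*f_E$ is continuous and $O(\lambda^{-82})$. We will show that, on $|E|<2+2\lambda$, the measure $d\cN$ has the density
\begin{equation}\label{dos}
\mathfrak n(E)=\EE\,(f_E*f_E)(E-\lambda V_0).
\end{equation}

Recall that $d\cN$ is the expectation of the spectral measure of $H$ at $\delta_0$. For $\operatorname{Im}z>0$,
\[
\langle\delta_0,(H-z)^{-1}\delta_0\rangle=-1/F(z),\qquad F(z)=z-\lambda V_0+m_+(z)+m_-(z).
\]
Here $m_\pm$ are the Weyl functions of the two half-line operators. They have the same law, and $V_0,m_+,m_-$ are independent. The function $x=-1/m_+$ satisfies $x=z-\lambda V_1-1/x'$, where $x'$ is the same function of the shifted potential.

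For almost every $E$, the boundary value $x(E+i0)$ exists almost surely. Its law is then a $\mu$-stationary measure on the closed upper half-plane. The open half-plane is invariant, and it carries no stationary probability measure. Indeed, a compact set $\Omega$ of measure greater than $\frac23$ would satisfy $\PP[X_n\Omega\cap\Omega\ne\emptyset]\ge\frac13$ for all $n$, contrary to \eqref{escape}. So $x(E+i0)$ has the law of $\cot\theta$ under $\nu_E$, and $-m_\pm(E+i0)$ have density $f_E$. Thus $F(E+i0)$ is real, and its law has a bounded continuous density whose value at $0$ is $\mathfrak n(E)$.

We now use spectral averaging, as in [S-W]. Let $\sigma_s$ be the spectral measure at $\delta_0$ of $H+s\langle\delta_0,\cdot\rangle\delta_0$. Its Borel transform is $1/(s-F)$. The imaginary part of $\int_{-r}^r(s-F(z))^{-1}ds$ is the angle subtended by $[-r,r]$ at $F(z)$, so it is bounded by $\pi$. Passing to boundary values gives, for $\varphi\in C_c((-2-2\lambda,2+2\lambda))$,
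\[
\frac1{2r}\int_{-r}^r\EE\int\varphi\,d\sigma_s\,ds=\int\varphi(E)\,\frac{\PP[|F(E+i0)|<r]}{2r}\,dE .
\]
Let $r\to0$. The left side tends to $\int\varphi\,d\cN$, since $\sigma_s$ is weakly continuous in $s$. The right side tends to $\int\varphi\,\mathfrak n\,dE$, by dominated convergence. This proves \eqref{dos}.

Next we compare two energies. In the following, $C_\lambda$ and $c_\lambda$ may depend on $\lambda$. By \eqref{escape}, $\|X_n\|$ is exponentially large outside an event of exponentially small probability. In that case $X_n$ maps the complement of an exponentially short arc into an exponentially short arc. Since $\nu_E(I)\le C_\lambda|I|^{1/2}$, it follows that
\[
\Big|\int\varphi\,d\nu_E-\frac1\pi\,\EE\int_\T\varphi(X_n\theta)\,d\theta\Big|\le C_\lambda e^{-c_\lambda n}\|\varphi\|_{C^1}.
\]
The second term on the left is Lipschitz in $E$, with constant $C^n\|\varphi\|_{C^1}$. Optimizing in $n$ shows that $\int\varphi\,d\nu_E$ is H\"older in $E$. In particular
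\[
\|(\rho_E-\rho_{E'})*k_T\|_\infty\le C_\lambda e^{2T}|E-E'|^{c_\lambda}.
\]
Interpolating between $L^1$ and $L^4$ in Theorem 1 gives $\|\rho_E-\rho_E*k_T\|_2\le C_\lambda T^{-A}$. Also $\|\rho_E*k_T\|_{C^1}\lesssim e^{2T}$. Replacing $\rho_E$ by $\rho_E*k_T$ in \eqref{dos}, we find
\[
|\mathfrak n(E)-\mathfrak n(E')|\le C_\lambda\big(T^{-A}+e^{3T}|E-E'|^{c_\lambda}\big).
\]
Take for $T$ a small multiple of $\log(1/|E-E'|)$, and recall that $d\cN$ is supported in $[-2-\lambda,2+\lambda]$. We have proved

\begin{theorem}
Let $A\ge2$. There is $\lambda_0=\lambda_0(\vartheta,A)>0$ such that, for every $0<\lambda<\lambda_0$, the IDS of $H=\Delta+\lambda V$ belongs to $C^1(\R)$. Moreover $\|\cN'\|_\infty\lesssim\lambda^{-82}$, and
\[
|\cN'(E)-\cN'(E')|\le C_\lambda\Big(\log\frac1{|E-E'|}\Big)^{-A}\qquad(0<|E-E'|\le\tfrac12).
\]
In particular, the IDS of the A-B model is Lipschitz on $\R$ for all sufficiently small $\lambda$.
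\end{theorem}

\section{Further comments}

The function $\cN'$ is Dini continuous and has compact support. By the Thouless formula, the Lyapunov exponent is therefore also in $C^1(\R)$. Han [H] has proved Poisson statistics for the eigenvalues unfolded by $\cN$, and in the usual linear scaling wherever $\cN'$ exists and is positive. At small disorder, Theorem 2 supplies the differentiability at every energy.

The powers of $\lambda$ in Theorems 1 and 2 have not been optimized. A more substantial limitation is that Lemma 10 gains only a power of $T$ at frequency $e^T$. We do not prove that $\rho_E$ is bounded, nor that $\cN$ is $C^k$ with $k\to\infty$ as $\lambda\to0$. The approach to higher smoothness in [B1] and [B2] requires a spectral gap at high frequencies. The known proofs of such gaps, going back to [B-G], start from non-concentration at scale $e^{-Cn}$, whereas Lemma 3 only reaches $e^{-n^4}$. We do not know how to close this gap for general $\lambda$. The argument above shows that it need not be closed in order to obtain absolute continuity and Lipschitz regularity.

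\end{document}
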